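\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Hyperbolicity for foliations and positivity of the canonical class}
\author{Claude}
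\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a holomorphic foliation of rank $r$, with arbitrary singularities, on a complex projective manifold. We show that $K_\F$ is pseudoeffective of numerical dimension at least $r$ if no entire curve is tangent to $\F$. The bound is optimal, and it extends Kobayashi's conjecture on the canonical class of a hyperbolic manifold to foliations of every rank. It is in fact enough that the leafwise Kobayashi--Royden metric be non-degenerate at one very general point. In the absence of tangent entire curves, we also prove that $K_\F$ is nef as soon as it is nef on the singular locus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A guiding principle of complex geometry is that a projective manifold which carries few holomorphic curves should have a positive canonical class. For rational curves, this principle is made precise by Mori theory. For entire curves, it is expressed by the conjectures of Kobayashi and Lang, \cite{kob,lang}, which predict that a hyperbolic manifold has ample canonical class.

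These predictions were confirmed very recently. The compact K\"ahler case was settled in \cite{oai}; see \cite{iwai} for an exposition. The K\"ahler assumption was removed in \cite{qt,lswz}. Moreover, Qin and Tian, \cite{qt}, showed that pseudo-Kobayashi hyperbolic projective varieties are of general type.

On the other hand, entire curves often come with a differential equation that they satisfy. For this reason hyperbolicity is also studied for manifolds equipped with a foliation or, more generally, for Demailly's directed manifolds, \cite{dem}. A foliation $\F$ has a canonical class $K_\F$ of its own, and one would like to know how much positivity the hyperbolicity of the leaves imposes on it. The hypothesis now concerns only the leaves, which are usually neither compact nor algebraic, whereas the conclusion has to hold on the ambient variety. Our main result answers this question in every rank.

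\begin{theorem}\label{main.thm}
Let $X$ be a complex projective manifold and let $\F$ be a foliation of rank $r\geq1$ on $X$, with arbitrary singularities. Assume that every holomorphic map $\C\to X$ tangent to $\F$ is constant. Then
\begin{itemize}
\item $K_\F$ is pseudoeffective and its numerical dimension satisfies $\nu(K_\F)\geq r$;
\item $K_\F\cdot C\geq0$ for every irreducible curve $C\not\subset\Sing\F$.
\end{itemize}
More generally, the first conclusion holds whenever there is one very general point $x\in X$ at which the vectors $f'(0)$ form a bounded set, as $f\colon\D\to X$ ranges over the holomorphic maps tangent to $\F$ with $f(0)=x$.
\end{theorem}

When the last condition holds at $x$, we say that $\F$ is hyperbolic at $x$. The inequality $\nu(K_\F)\geq r$ is optimal for all $r$ and all dimensions, and it becomes false if $\nu$ is replaced by the Kodaira dimension, cf.\ Remark \ref{sharp.rmk}.

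The two extreme ranks were understood before. For $\F=T_X$ the inequality says that $K_X$ is big, which is the subject of the papers quoted above. For $r=1$ it is a form of Brunella's theorem on the plurisubharmonic variation of the leafwise Poincar\'e metric, \cite{bru}, whose proof rests on the uniformization of the leaves. In intermediate rank, the case of a smooth fibration follows by combining \cite{oai} with Schumacher's theorem on the variation of K\"ahler--Einstein metrics, \cite{sch}. For foliations of rank two on threefolds with mild singularities, Spicer and Svaldi, \cite{ss}, deduced the nefness of $K_\F$ from an algebraic hyperbolicity assumption by means of the Minimal Model Program.

We obtain Theorem \ref{main.thm} by constructing a metric on $K_\F$, which plays in higher rank the role of Brunella's metric.

\begin{theorem}\label{metric.thm}
Let $\F$ be a foliation of rank $r\geq 1$ on a complex projective manifold $X$. There is a countable union $\Sigma\supset\Sing\F$ of proper closed subvarieties of $X$ with the following property.

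If $\F$ is hyperbolic at some point of $X\setminus\Sigma$, then $K_\F$ has a singular Hermitian metric with positive curvature current $\Theta$, whose dual metric $\|\cdot\|$ satisfies:
\begin{enumerate}
\item[(i)] for almost every $x\in X$ and every basis $v_1,\dots,v_r$ of $\F_x$,
\[
\det\big(\Theta_{\rm ac}(v_i,v_j)\big)\geq\|v_1\wedge\dots\wedge v_r\|^2>0;
\]
\item[(ii)] if $x\notin\Sigma$ and $q$ is a positive definite Hermitian form on $\F_x$ such that $q(f'(0))\leq1$ for all $f\colon\D\to X$ tangent to $\F$ with $f(0)=x$, then for every basis of $\F_x$
\[
\|v_1\wedge\dots\wedge v_r\|^2\geq e^{-4}\det\big(q(v_i,v_j)\big).
\]
\end{enumerate}
\end{theorem}

Read in the opposite direction, these results produce holomorphic curves. For example, the non-hyperbolicity of Calabi--Yau manifolds has the following counterpart.

\begin{theorem}[cf.\ Corollary \ref{cy.cor}]
Let $\F\neq0$ be a foliation on a projective manifold. Assume that $K_\F\equiv0$, or that $\F$ is the symplectic foliation of a Poisson structure. Then $\F$ is not hyperbolic at a very general point, and there is a non-constant entire curve tangent to $\F$.
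\end{theorem}

\subsection*{Sketch of the proof}
In a foliated chart, the weight $w$ of the required metric has to satisfy two conditions: it is plurisubharmonic in all the variables, and its Monge--Amp\`ere determinant along the leaves is at least $e^w$. We call a smooth metric a supersolution if one of these two conditions fails at each point. By Perron's method, in the viscosity framework of \cite{cil,egz}, the infimum of all supersolutions satisfies both conditions unless it is identically $-\infty$. It is therefore enough to bound all supersolutions from below at one point.

To do so, we almost maximize a functional of the form $|f'(0)|^2-T(f)$ over a class of discs, where $T$ is a Nevanlinna characteristic. We then deform the disc along a holomorphic frame that is almost unitary on the boundary, and estimate the determinant of the frame at the centre by Jensen's formula. This scheme is taken from \cite{oai}. Frames of this kind also appear in \cite{dgx}, and disc functionals are developed further in \cite{lswz,qt}.

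Two difficulties have to be overcome. The first is that discs contained in leaves cannot detect a failure of plurisubharmonicity in a transverse direction. We work instead with discs in the ambient manifold that have bounded characteristic and a contact of high, but finite, order with a leaf. Their derivatives at the centre are still controlled by hyperbolicity, while their boundaries can be moved in every direction, as in Poletsky's theory of discs, \cite{pol}. The second difficulty is that this class of discs is not compact, so that the deformations must have a uniform size along a maximizing sequence. We arrange this by adding a Toeplitz determinant to the functional.

Section \ref{fol.sect} collects the facts about foliations that we need, and Section \ref{mod.sect} reduces the problem to a locally free sheaf of vector fields. Section \ref{disc.sect} deals with discs and their deformations, and Section \ref{super.sect} with Perron's method. Hyperbolicity is discussed in Section \ref{hyp.sect}. We prove Theorem \ref{metric.thm} in Section \ref{proof.sect} and derive the remaining statements in Section \ref{nef.sect}.

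\subsection*{Notation and Conventions}
We work over $\C$. The open unit disc is $\D$. The symbol $\oint$ denotes the mean value over a circle, which is $\partial\D$ unless indicated otherwise, and $\|a\|_2^2:=\oint|a|^2$. For vectors $a,F\in\C^{\ell+1}$ we write $a\cdot F=\sum a_iF_i$. An object is holomorphic on $\overline\D$ if it is holomorphic on a neighbourhood of $\overline\D$.

Real $(1,1)$-forms are identified with Hermitian forms, in such a way that $\ddb w$ has matrix $(w_{j\bar k})$. We abbreviate $Q(v,v)$ to $Q(v)$. The curvature of a metric on a line bundle $L$ represents $2\pi c_1(L)$. The absolutely continuous part of a positive current $\Theta$ is $\Theta_{\rm ac}$.

\section{Foliations and their canonical classes}\label{fol.sect}

Let $X$ be a projective manifold of dimension $n$.

\begin{definition}
A foliation on $X$ is a saturated subsheaf $\F\subset T_X$ closed under the Lie bracket. Its canonical bundle is $K_\F:=(\det\F)^*$. We denote by $X^\circ$ the largest open set on which $\F$ is a subbundle, and we set $\Sing\F:=X\setminus X^\circ$.
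\end{definition}

The set $\Sing\F$ has codimension at least two. For $x\in X^\circ$ we write $\F_x\subset T_xX$ for the fibre of $\F$. Let $V_\F$ be the closure of $\F|_{X^\circ}$ in the total space of $T_X$. A holomorphic map $f$ from $\D$ or $\C$ to $X$ is \emph{tangent to $\F$} if $f'$ takes values in $V_\F$. When $f(0)\in X^\circ$, the identity theorem shows that this happens exactly when the germ of $f$ at $0$ lies in a leaf.

\begin{definition}
Let $L$ be a pseudoeffective divisor and $H$ an ample divisor. The numerical dimension $\nu(L)$ is the largest integer $j\leq n$ such that
\[
\liminf_{t\to0^+}\,t^{\,j-n}\vol(L+tH)>0.
\]
If $L$ is not pseudoeffective, we set $\nu(L)=-\infty$.
\end{definition}

This number is independent of $H$. When $L$ is nef, it is the largest $j$ for which $L^j\cdot H^{n-j}\neq0$.

\begin{lemma}\label{vol.lemma}
Let $\F$ have rank $r$, let $\Theta\in2\pi c_1(K_\F)$ be a closed positive current and let $\omega_X\in2\pi c_1(H)$ be a K\"ahler form. Then, for all $t>0$,
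\[
\vol(K_\F+tH)\geq\frac{t^{n-r}}{(2\pi)^n}\int_{X^\circ}\frac{\det(\Theta_{\rm ac}|_\F)}{\det(\omega_X|_\F)}\,\omega_X^n.
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 1.2]{bou}, the volume of a pseudoeffective line bundle $L$ is the supremum of $\int T_{\rm ac}^n$ over the closed positive currents $T\in c_1(L)$. Hence $(2\pi)^n\vol(K_\F+tH)\geq\int(\Theta_{\rm ac}+t\omega_X)^n$ for rational $t$, and for all $t$ by continuity. If $Q$ is a semipositive matrix, then $\det(Q+tI)$ is at least $t^{n-r}$ times any principal $r\times r$ minor of $Q$. The lemma follows.
\end{proof}

The case in which $K_\F$ is not pseudoeffective is covered by a theorem of Campana and P\u aun.

\begin{theorem}[\cite{bdpp,cp}]\label{cp.thm}
If $K_\F$ is not pseudoeffective, then $X$ is dominated by a family of rational curves tangent to $\F$.
\end{theorem}

Indeed, by \cite{bdpp} the sheaf $\F$ has positive slope for some movable class. Its maximal destabilizing subsheaf is then a foliation of positive minimal slope, and by \cite[Theorem 1.1]{cp} such a foliation has algebraic leaves with rationally connected closures.

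\section{Locally free modifications}\label{mod.sect}

We shall not need to resolve the singularities of $\F$. The following weaker statement is sufficient.

\begin{lemma}\label{mod.lemma}
Let $\F$ be a foliation of rank $r$ on $X$. There are a projective manifold $Y$, a birational morphism $\pi\colon Y\to X$, a vector bundle $\A$ of rank $r$ on $Y$ and a morphism $\rho\colon\A\to T_Y$ such that:
\begin{enumerate}
\item[(i)] $\pi$ maps $Y^\circ:=\pi^{-1}(X^\circ)$ isomorphically onto $X^\circ$, and $\rho$ identifies $\A|_{Y^\circ}$ with $\F|_{X^\circ}$;
\item[(ii)] $K_\A:=(\det\A)^*$ is the sum of $\pi^*K_\F$ and an effective exceptional divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\pi$, an isomorphism over $X^\circ$, so that $Y$ is smooth and projective and $\A_0:=\pi^*\F/\text{torsion}$ is locally free. The exceptional locus is a divisor $E$, since $X$ is smooth. The map $T_Y\to\pi^*T_X$ is an isomorphism off $E$, so $\pi^*T_X(-lE)\subset T_Y$ for $l\gg0$. Thus $\A:=\A_0(-lE)$ maps to $T_Y$ and satisfies (i). The bundles $(\det\A_0)^*$ and $\pi^*K_\F$ differ by a divisor supported on $E$, so (ii) holds for $l\gg0$.
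\end{proof}

We fix such a modification until the end of Section \ref{proof.sect}, and we identify $Y^\circ$ with $X^\circ$. We also fix an embedding $Y\subset\mathbb P^\ell$, with affine cone $\widehat Y\subset\C^{\ell+1}$, projection $\pr\colon\widehat Y\setminus\{0\}\to Y$ and Fubini--Study form $\omega=\ddb\log|Z|^2$.

Let $|\cdot|_0$ be a smooth Hermitian metric on $\det\A$. The curvature of $K_\A$ is the form $\kappa$ given locally by $\ddb\log|s|_0^2$, where $s$ is a generator of $\det\A$. For a smooth function $\phi$ and a Hermitian form $Q$ on $\A_y$, we put
\[
\theta_\phi:=\kappa+\ddb\phi,\qquad {\det}_0\,Q:=\frac{\det\big(Q(v_i,v_j)\big)}{|v_1\wedge\dots\wedge v_r|_0^2},
\]
where $v_1,\dots,v_r$ is any basis of $\A_y$.

\section{Holomorphic discs and their deformations}\label{disc.sect}

\subsection{The characteristic}
A \emph{disc} is a map $f\colon\overline\D\to Y$ which is holomorphic on $\overline\D$. If $\theta$ is a smooth closed real $(1,1)$-form on $Y$, we choose $w$ with $\ddb w=f^*\theta$ and set
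\[
T_\theta(f):=\oint w-w(0)=\frac2\pi\int_\D\log\frac1{|z|}\;\theta(f'(z))\,dA(z),
\]
where $dA$ is the Lebesgue measure. In particular, $T_\omega\geq0$.

Every disc has a holomorphic lift $F\colon\overline\D\to\widehat Y\setminus\{0\}$. A positive real analytic function on $\partial\D$ is the modulus of a nowhere vanishing holomorphic function on $\overline\D$. We can therefore choose $F$ with $|F|=1$ on $\partial\D$, and we call such a lift \emph{normalized}. It satisfies
\begin{equation}\label{norm.eq}
|F|\leq1\ \text{ on }\overline\D,\qquad |F(0)|^2=e^{-T_\omega(f)}.
\end{equation}

\subsection{Toeplitz determinants}
Give $\C[z]/(z^N)$ the inner product for which the monomials are orthonormal. For a lift $F$ of $f$, consider the surjective map
\[
L_N\colon\big(\C[z]/(z^N)\big)^{\ell+1}\to\C[z]/(z^N),\qquad a\mapsto a\cdot F,
\]
and define
\[
S_N(f):=\frac1N\log\det(L_NL_N^*)-\log|F(0)|^2.
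\]
Multiplying $F$ by a unit $g$ multiplies the determinant by $|g(0)|^{2N}$. Hence $S_N(f)$ does not depend on the lift. The first part of the next lemma is a variant of Szeg\H o's limit theorem, cf.\ \cite{gs}.

\begin{lemma}\label{szego.lemma}
Let $f$ be a disc with normalized lift $F$.
\begin{enumerate}
\item[(i)] We have $S_N(f)\leq T_\omega(f)$, and $S_N(f)\to T_\omega(f)$ as $N\to\infty$.
\item[(ii)] Assume that $T_\omega(f)\leq M$ and $T_\omega(f)-S_N(f)\leq\delta$. Then there is a holomorphic map $a\colon\overline\D\to\C^{\ell+1}$, bounded by a constant depending only on $N,M,\delta$, such that $b:=a\cdot F$ satisfies $|b|\leq1$ and $|b(0)|\geq e^{-\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_j=\det(L_jL_j^*)$ and $D_0=1$. Multiplication by $F_i$ is lower triangular, so $L_jL_j^*$ is the leading $j\times j$ block of $L_{j+1}L_{j+1}^*$. By Cramer's rule, $\mu_j:=D_j/D_{j+1}$ is the last diagonal entry of $(L_{j+1}L_{j+1}^*)^{-1}$. That is,
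\[
\mu_j=\min\big\{\|a\|_2^2\;:\;a\cdot F\equiv z^j \bmod z^{j+1}\big\}.
\]
Here $a$ may range over all holomorphic maps, and the minimum is attained by a polynomial of degree at most $j$. By \eqref{norm.eq},
\begin{equation}\label{cesaro.eq}
T_\omega(f)-S_N(f)=\frac1N\sum_{j=0}^{N-1}\log\mu_j.
\end{equation}

(i) Every competitor satisfies $1\leq\|a\cdot F\|_2\leq\|a\|_2$, so $\mu_j\geq1$. By \eqref{cesaro.eq}, it remains to show that $\mu_j\to1$. Since $F$ has no zero, there is a holomorphic $a^0$ on $\overline\D$ with $a^0\cdot F=1$. On $\partial\D$ write $z^j\overline F=p_j+n_j$, where the polynomial $p_j$ collects the non-negative Fourier modes. Then $\|p_j\|_2\leq1$ and $\|n_j\|_2\to0$. The holomorphic function $\epsilon_j=z^j-p_j\cdot F$ equals $n_j\cdot F$ on $\partial\D$, so $\|\epsilon_j\|_2\to0$. Now $a=p_j+\epsilon_ja^0$ satisfies $a\cdot F=z^j$ and $\|a\|_2\leq1+o(1)$.

(ii) By \eqref{cesaro.eq}, $\mu_j\leq e^\delta$ for some $j<N$. Thus there is a polynomial $p$ of degree at most $j$ with
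\[
p\cdot F=z^jb_0,\qquad b_0(0)=1,\qquad\|b_0\|_2^2\leq\|p\|_2^2\leq e^\delta.
\]
Both $|p|$ and $|b_0|$ are at most $(Ne^\delta)^{1/2}$ on $\overline\D$. Choose a unit vector $c$ such that $G:=c\cdot F$ has $G(0)=|F(0)|\geq e^{-M/2}$. Let $P$ be the Taylor polynomial of $1/G$ of degree less than $j$, and write $1=PG+z^jQ$. As $|G|\leq1$, the functions $P$ and $Q$ are bounded on $\overline\D$ in terms of $N$ and $M$. Moreover,
\[
b_0=(b_0Pc+Qp)\cdot F.
\]
Let $g$ be holomorphic and nowhere zero on $\overline\D$, with $|g|=2/(1+|b_0|^2)$ on $\partial\D$. Put $a=g\,(b_0Pc+Qp)$. Then $a$ is bounded as required, and $b=gb_0$ satisfies $|b|\leq1$. By concavity of the logarithm,
\[
\log|b(0)|=-\oint\log\frac{1+|b_0|^2}2\geq-\log\frac{1+e^\delta}2\geq-\delta.\qedhere
\]
\end{proof}

\subsection{Frames and deformations}

\begin{lemma}\label{frame.lemma}
Let $\E$ be a Hermitian holomorphic vector bundle on $Y$ and let $f$ be a disc. Then $f^*\E$ has holomorphic frames on $\overline\D$ whose Gram matrices are arbitrarily close to the identity, uniformly on $\partial\D$.
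\end{lemma}

\begin{proof}
Trivialize $f^*\E$, and approximate the matrix of the metric on $\partial\D$ by a positive definite trigonometric polynomial $P$. By the matrix Fej\'er--Riesz theorem, \cite{ros}, we have $P=Q^*Q$ on $\partial\D$ for a polynomial matrix $Q$ which is invertible on $\overline\D$. Take the columns of $Q^{-1}$.
\end{proof}

In the next lemma, it is essential that the constants do not depend on the disc.

\begin{lemma}\label{deform.lemma}
Let $\E$ be a vector bundle on $Y$ with a morphism $\rho\colon\E\to T_Y$. Every sufficiently large integer $m$ has the following property. Given a Hermitian metric on $\E$, a smooth closed real $(1,1)$-form $\theta$ and $A>0$, there are $\sigma_0,C>0$ for which the statement below holds.

Let $f$ be a disc with normalized lift $F$, and let $b=a\cdot F$ with $a$ holomorphic on $\overline\D$ and $|a|\leq A$. Let $B$ be a holomorphic section of $f^*\E$ with $|B|\leq2$ on $\partial\D$, and let $l\geq1$ be an integer. Then there is a holomorphic family of discs $f_\tau$, $|\tau|\leq\sigma_0$, with $f_0=f$, such that:
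\begin{enumerate}
\item[(i)] $f_\tau\equiv f\bmod z^l$ and $\partial_\tau f_\tau|_{\tau=0}=z^lb^m\rho(B)$;
\item[(ii)] $T_\omega(f_\tau)\leq T_\omega(f)+1$, and $\tau\mapsto S_N(f_\tau)$ is subharmonic for every $N$;
\item[(iii)] for $0<\sigma\leq\sigma_0$,
\[
\oint_{|\tau|=\sigma}T_\theta(f_\tau)\leq T_\theta(f)+\sigma^2\oint|b|^{2m}\,\theta(\rho B)+C\sigma^3;
\]
\item[(iv)] if $y$ is a germ of holomorphic function at $f(0)$ with $dy\circ\rho=0$, then $y\circ f_\tau=y\circ f$ near $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $d\gg0$, the bundle $\E(d)$ is generated by sections $\xi_1,\dots,\xi_s$. By the Euler sequence and Serre vanishing, we may assume that each $\rho(\xi_j)$ is induced by a vector field $\hat\xi_j$ on $\C^{\ell+1}$ whose coefficients are homogeneous polynomials of degree $d+1$. These fields vanish at $0$ and are tangent to $\widehat Y\setminus\{0\}$. Let $\Psi(c,Z)$ be the time one flow of $\sum c_j\hat\xi_j$. For some $c_0>0$, it is holomorphic on $\{|c|<2c_0,\ |Z|<2\}$, it preserves $\widehat Y\setminus\{0\}$, and $|\Psi(c,Z)|^2\leq e$ when $|c|\leq c_0$ and $|Z|\leq1$.

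The $\xi_j$ define a surjection $\E^*(-d)^{\oplus s}\to\E\otimes\E^*$. By Serre vanishing, for $m\gg0$ and every monomial $Z^I$ of degree $m$ we can write
\[
Z^I\,{\rm id}_\E=\sum_j\xi_j\otimes\eta_{I,j},\qquad\eta_{I,j}\in H^0(Y,\E^*(m-d)).
\]
The lift $F$ trivializes $f^*\OO_Y(1)$, so $\xi_j(F)$ and $\eta_{I,j}(F)$ are sections of $f^*\E$ and $f^*\E^*$. Expanding $b^m=(a\cdot F)^m$, we find
\[
b^mB=\sum_jc_j\,\xi_j(F),\qquad c_j:=\sum_I\binom mI a^I\,\langle\eta_{I,j}(F),B\rangle.
\]
On $\partial\D$ we have $|c|\leq C_1$, where $C_1$ is independent of $f,a,B$. By the maximum principle, the same bound holds on $\overline\D$. Put $\sigma_0=c_0/C_1$ and
\[
F_\tau(z):=\Psi\big(\tau z^lc(z),F(z)\big),\qquad f_\tau:=\pr\circ F_\tau.
\]
This family is holomorphic near $\{|\tau|\leq\sigma_0\}\times\overline\D$ and satisfies (i). For $z$ near $0$, the flow line from $F(z)$ to $F_\tau(z)$ projects into a small neighbourhood of $f(0)$, and $y$ is constant along its projection. This proves (iv).

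Since $F_\tau(0)=F(0)$ and $|F_\tau|^2\leq e$, we have $T_\omega(f_\tau)\leq T_\omega(f)+1$. By the Cauchy--Binet formula, the determinant $\det(L_NL_N^*)$ associated with $F_\tau$ is a sum of squared moduli of holomorphic functions of $\tau$. Its logarithm is therefore subharmonic, and (ii) follows.

For (iii), let $w(\tau,z)$ be a potential for the pullback of $\theta$ to the bidisc. The function $w(\cdot,0)$ is harmonic, because $f_\tau(0)$ is constant. Hence
\[
\oint_{|\tau|=\sigma}T_\theta(f_\tau)-T_\theta(f)=\oint_{|z|=1}\Big(\oint_{|\tau|=\sigma}w(\tau,z)-w(0,z)\Big).
\]
For $|z|=1$, the curve $\tau\mapsto f_\tau(z)$ belongs to the compact family $\tau\mapsto\pr\Psi(\tau c,Z)$, with $|c|\leq C_1$, $Z\in\widehat Y$ and $|Z|=1$. Thus $w_{\tau\bar\tau}(\tau,z)=\theta(\partial_\tau f_\tau(z))$ is uniformly Lipschitz in $\tau$. By Jensen's formula, the expression in brackets is $\sigma^2|b|^{2m}\theta(\rho B)+O(\sigma^3)$, with a uniform constant.
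\end{proof}

\section{Supersolutions}\label{super.sect}

For $y\in Y$, let $\Gamma_y$ be the set of pairs $(s,Q)$, where $s\in\mathbb R$ and $Q$ is a Hermitian form on $T_yY$, such that
\[
Q\geq0\qquad\text{and}\qquad{\det}_0(\rho^*Q)\geq e^s.
\]
The union of the $\Gamma_y$ is closed. Each $\Gamma_y$ is stable under decreasing $s$ and under increasing $Q$.

\begin{definition}
A smooth function $\phi$ on an open subset of $Y$ is a supersolution if $(\phi(y),\theta_\phi(y))\notin\Gamma_y$ at every point $y$. We denote by $\mathcal S$ the set of supersolutions defined on the whole of $Y$.
\end{definition}

Large constants belong to $\mathcal S$. The defining condition can be expressed by a trace inequality, which is the form needed for the second variation.

\begin{lemma}\label{trace.lemma}
For every $\phi\in\mathcal S$ there are smooth Hermitian metrics $h$ on $\A$ and $g$ on $T_Y$ such that
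\[
{\det}_0\,h<e^\phi\qquad\text{and}\qquad\tr_h\rho^*\theta_\phi+\tr_g\theta_\phi<r.
\]
\end{lemma}

\begin{proof}
In terms of the dual metrics, both conditions are open and convex, since $\log\det$ is concave and the traces are linear. By a partition of unity, it suffices to work at one point. If $\theta_\phi\geq0$ there, then ${\det}_0(\rho^*\theta_\phi)<e^\phi$. We take $h$ slightly larger than $\rho^*\theta_\phi$, and then $g$ very large. Otherwise $\theta_\phi$ has a negative eigenvalue. We then take any $h$ with ${\det}_0h<e^\phi$, and we choose $g$ diagonal with respect to $\theta_\phi$ and very small in a negative direction.
\end{proof}

\begin{lemma}\label{glue.lemma}
Let $\phi\in\mathcal S$ and let $\Omega\subset Y$ be open. Let $\psi$ be a supersolution near $\overline\Omega$ with $\psi>\phi$ on $\partial\Omega$. For every $\epsilon>0$ there is $\phi'\in\mathcal S$ such that $\phi'\leq\phi$ on $Y$ and $\phi'\leq\psi+\epsilon$ on $\Omega$.
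\end{lemma}

\begin{proof}
By Sard's theorem, after adding to $\psi$ a constant in $(0,\epsilon)$, we may assume that $0$ is a regular value of $\beta:=\psi-\phi$. For small $s>0$, the set $K_s:=\overline\Omega\cap\{|\beta|\leq s\}$ is a compact subset of $\Omega$, on which $|\partial\beta|$ has a positive lower bound independent of $s$.

Let $\chi$ be a smooth concave function with $\chi(t)=\min(t,0)$ for $|t|\geq1$ and $\chi''<0$ on $(-1,1)$. Put $\phi'=\phi+s\chi(\beta/s)$ on $\Omega$ and $\phi'=\phi$ elsewhere. This function is smooth, and $\phi'\leq\min(\phi,\psi)$ on $\Omega$. Off $K_s$ it agrees locally with $\phi$ or with $\psi$. On $K_s$ it differs from both by $O(s)$, and
\[
\theta_{\phi'}=\chi'\theta_\psi+(1-\chi')\theta_\phi+s^{-1}\chi''\,i\partial\beta\wedge\bar\partial\beta,
\]
where the derivatives of $\chi$ are evaluated at $\beta/s$.

By compactness, there is $\gamma>0$ such that neither $(\phi-\gamma,\theta_\phi+\gamma\omega)$ nor $(\psi-\gamma,\theta_\psi+\gamma\omega)$ lies in $\Gamma_y$ for any $y\in\overline\Omega$. Choose $t_0<1$ close to $1$, independently of $s$. Where $t_0\leq|\beta/s|\leq1$, the number $\chi'$ is close to $0$ or to $1$, so that $\theta_{\phi'}\leq\theta_\phi+\gamma\omega$ or $\theta_{\phi'}\leq\theta_\psi+\gamma\omega$. Hence $\phi'$ is a supersolution at these points when $s$ is small. Where $|\beta/s|\leq t_0$, the last term gives $\theta_{\phi'}$ a negative eigenvalue when $s$ is small. Thus $\phi'\in\mathcal S$.
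\end{proof}

\begin{proposition}\label{perron.prop}
Assume that $u:=\inf_{\phi\in\mathcal S}\phi$ is not identically $-\infty$. Then $u$ is $\kappa$-plurisubharmonic, and $\Theta:=\kappa+\ddb u$ satisfies ${\det}_0(\rho^*\Theta_{\rm ac})\geq e^u$ almost everywhere.
\end{proposition}

\begin{proof}
The function $u$ is upper semicontinuous. Let $\psi$ be smooth near a point $y$, with $\psi\geq u$ and $\psi(y)=u(y)$. We claim that
\begin{equation}\label{visc.eq}
(\psi(y),\theta_\psi(y))\in\Gamma_y.
\end{equation}
Suppose not, and take coordinates $z$ centred at $y$. For small $\gamma,R>0$, the function $\psi_1=\psi+\gamma(|z|^2-R^2/2)$ is a supersolution near the closure of the ball $\Omega=\{|z|<R\}$. It satisfies $\psi_1>u$ on $\partial\Omega$ and $\psi_1(y)<u(y)$. By compactness, there are finitely many elements of $\mathcal S$ whose minimum is smaller than $\psi_1$ on $\partial\Omega$. Applying Lemma \ref{glue.lemma} repeatedly, with the open set $Y$, we get a single $\phi\in\mathcal S$ with this property. Applying it once more, to $\phi$, $\psi_1$ and $\Omega$, we get $\phi'\in\mathcal S$ with $\phi'(y)<u(y)$. This contradiction proves \eqref{visc.eq}.

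An upper semicontinuous function, not identically $-\infty$, on a connected manifold is plurisubharmonic exactly when all test functions touching it from above have semipositive complex Hessian; see \cite[Proposition 1.3]{egz}. Hence $u$ is $\kappa$-plurisubharmonic.

For the last assertion, take coordinates on an open subset of $Y^\circ$ in which $\F$ is spanned by $\partial_1,\dots,\partial_r$. Put $w=u+\log|\partial_1\wedge\dots\wedge\partial_r|_0^2$. For a positive definite Hermitian $r\times r$ matrix $\alpha$ of determinant one, let $\Delta_\alpha=\sum_{j,k\leq r}\alpha_{jk}\partial_j\bar\partial_k$. By \eqref{visc.eq} and the inequality between arithmetic and geometric means, every smooth function $\psi$ touching $w$ from above at $y$ satisfies
\[
\Delta_\alpha\psi(y)\geq re^{w(y)/r}.
\]

Choose a closed coordinate ball $\overline B$ of radius $3R$ at whose centre $w$ is finite, and let $B'$ be the concentric ball of radius $R$. Such balls $B'$ cover the chart. The functions
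\[
w^\epsilon(z):=\sup_{y\in\overline B}\big(w(y)-\epsilon^{-1}|z-y|^2\big)
\]
are semiconvex and decrease to $w$ on $B'$ as $\epsilon\to0$. For small $\epsilon$ and $z\in B'$, the supremum is attained at an interior point $y$, and $w(y)\geq w(z)$. A test function touching $w^\epsilon$ from above at $z$ gives, after a translation and the addition of a constant, one touching $w$ from above at $y$. By Alexandrov's theorem, $\Delta_\alpha w^\epsilon\geq re^{w/r}$ almost everywhere on $B'$. This inequality also holds for distributions, because the singular part of the Hessian of a semiconvex function is semipositive. In the limit, $\Delta_\alpha w\geq re^{w/r}$ as measures.

We now take absolutely continuous parts and let $\alpha$ run through a countable dense set. Since $\inf_\alpha\tr(\alpha Q)=r(\det Q)^{1/r}$ for $Q\geq0$, the required inequality follows.
\end{proof}

\section{Hyperbolicity along a foliation}\label{hyp.sect}

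\begin{definition}
For $x\in X^\circ$, let $I_x\subset\F_x$ be the set of vectors $f'(0)$, where $f\colon\D\to X$ is tangent to $\F$ and $f(0)=x$. We say that $\F$ is hyperbolic at $x$ if $I_x$ is bounded. A positive definite Hermitian form $q$ on $\F_x$ is admissible if $q\leq1$ on $I_x$.
\end{definition}

Thus $I_x$ is the indicatrix of the Kobayashi--Royden metric along $\F$, and $\F$ is hyperbolic at $x$ exactly when an admissible form exists.

Fix $x\in Y^\circ$. Let $y_1,\dots,y_{n-r}$ be local first integrals of $\F$ which vanish at $x$ and have independent differentials. For $k\geq2$, let $\mathcal D_k$ be the set of discs $f$ in $Y$ such that
\[
f(0)=x\qquad\text{and}\qquad y_i\circ f\equiv0\bmod z^k\ \text{ for all }i.
\]
These discs need not be tangent to $\F$, but they satisfy $f'(0)\in\F_x$.

\begin{lemma}\label{compact.lemma}
Let $q$ be an admissible form at $x$ and let $M>0$. There is $k\geq2$ such that $q(f'(0))\leq2$ for all $f\in\mathcal D_k$ with $T_\omega(f)\leq M$.
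\end{lemma}

\begin{proof}
Otherwise there are $f_k\in\mathcal D_k$ with $T_\omega(f_k)\leq M$ and $q(f_k'(0))>2$. By \eqref{norm.eq} and Montel's theorem, a subsequence of their normalized lifts converges to a map $F\colon\D\to\widehat Y$ with $F(0)\neq0$. After removing common zeros, $F$ defines a holomorphic map $f\colon\D\to Y$, and $f_k\to f$ uniformly near $0$. Each $y_i\circ f$ vanishes to infinite order at $0$, so $\pi\circ f$ is tangent to $\F$. But $q(f'(0))\geq2$, which contradicts the admissibility of $q$.
\end{proof}

\section{Proof of Theorem \ref{metric.thm}}\label{proof.sect}

Suppose first that $K_\F$ is not pseudoeffective. By Theorem \ref{cp.thm}, there is a dominant family $\mathbb P^1\times W\to X$ of non-constant curves tangent to $\F$. The locus where the derivative along $\mathbb P^1$ is non-zero still dominates $X$, and $\F$ is not hyperbolic at any point of $X^\circ$ in its image. The theorem then holds vacuously, with $\Sigma$ a proper closed subset.

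From now on $K_\F$ is pseudoeffective, and so is $K_\A$ by Lemma \ref{mod.lemma}. Let $H_Y$ be the hyperplane class of $Y$. We define $\Sigma$ to be the union of $\Sing\F$ and of the images in $X$ of the stable base loci of the big divisors $K_\A+tH_Y$, for $t\in\mathbb Q_{>0}$.

Fix $x\notin\Sigma$, an admissible form $q$ at $x$ and $\phi\in\mathcal S$. In Steps 1--4 we prove that
\begin{equation}\label{key.eq}
e^{\phi(x)}\geq e^{-4}\,{\det}_0\,q.
\end{equation}
We fix an integer $m$ for which Lemma \ref{deform.lemma} holds both for $\rho\colon\A\to T_Y$ and for the identity of $T_Y$, and we put $\delta:=1/(4mr)$.

\medskip
\noindent\textbf{\textit{Step 1. The class of discs.}}

Let $h$ and $g$ be given by Lemma \ref{trace.lemma}. Choose a rational $t>0$ so small that, with $\theta:=\theta_\phi+t\omega$ and $\theta':=\theta_\phi+2t\omega$, we still have
\begin{equation}\label{trace.eq}
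\tr_h\rho^*\theta'+\tr_g\theta'<r\quad\text{on }Y.
\end{equation}
As $x\notin\Sigma$, some multiple $p\,(K_\A+\frac t2H_Y)$ has a section $s$ with $s(x)\neq0$. For every disc with $f(0)=x$, Jensen's formula gives
\[
p\,T_{\kappa+t\omega/2}(f)\geq\log|s(x)|^2-\sup_Y\log|s|^2.
\]
Since $T_{\ddb\phi}$ is bounded, there is a constant $C_0$ such that
\begin{equation}\label{coercive.eq}
T_\theta(f)\geq\tfrac t2\,T_\omega(f)-C_0\qquad\text{whenever }f(0)=x.
\end{equation}
Choose $M>0$ such that, for these discs, $T_\theta(f)\leq3$ implies $T_\omega(f)\leq M$. By Lemma \ref{compact.lemma}, there is $k\geq2$ such that $q(f'(0))\leq2$ on
\[
\mathcal D:=\{f\in\mathcal D_k\;:\;T_\omega(f)\leq M+1\}.
\]

\medskip
\noindent\textbf{\textit{Step 2. Almost extremal discs.}}

On $\mathcal D$ consider the functionals
\begin{align*}
\Phi(f)&:=q(f'(0))-T_\theta(f),\\
\Phi_N(f)&:=q(f'(0))+tS_N(f)-T_{\theta'}(f)=\Phi(f)-t\big(T_\omega(f)-S_N(f)\big).
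\end{align*}
They vanish on the constant disc, and $\sup\Phi$ is finite by \eqref{coercive.eq}. By Lemma \ref{szego.lemma}(i), $\Phi_N\leq\Phi$ and $\Phi_N\to\Phi$ pointwise. We can therefore fix $N$ such that
\[
\sup\Phi-\sup\Phi_N\leq t\delta/2.
\]
Let $0<\eta\leq\min(1,t\delta/2)$, to be specified in Step 3, and take $f\in\mathcal D$ with $\Phi_N(f)\geq\sup\Phi_N-\eta$. Then $\Phi(f)\geq-1$ and $\Phi(f)-\Phi_N(f)\leq t\delta$. Consequently,
\begin{equation}\label{bounds.eq}
T_\theta(f)\leq3,\qquad T_\omega(f)\leq M,\qquad T_\omega(f)-S_N(f)\leq\delta.
\end{equation}
Lemma \ref{szego.lemma}(ii) provides $b=a\cdot F$ with $|b|\leq1$, $|b(0)|\geq e^{-\delta}$ and $|a|\leq A$. The constant $A$ depends only on $N,M,\delta$; in particular, it is independent of $\eta$ and $f$.

\medskip
\noindent\textbf{\textit{Step 3. The second variation.}}

The inequalities \eqref{trace.eq} and ${\det}_0h<e^\phi$ are strict. Hence Lemma \ref{frame.lemma} gives holomorphic frames $B_1,\dots,B_r$ of $f^*\A$ and $B'_1,\dots,B'_n$ of $f^*T_Y$ which, on $\partial\D$, have norm at most $2$ for $h$ and $g$ respectively, and satisfy
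\begin{equation}\label{frames.eq}
\sum_{j=1}^r\theta'(\rho B_j)+\sum_{j=1}^n\theta'(B_j')\leq r,\qquad e^{\phi\circ f}\,|B_1\wedge\dots\wedge B_r|_0^2\geq1.
\end{equation}
Apply Lemma \ref{deform.lemma}, with the form $\theta'$, to each $B_j$ with $l=1$ and to each $B_j'$ with $l=k$. We obtain $r+n$ families $f_\tau$, with constants $\sigma_0$ and $C$ that are independent of $\eta$ and $f$.

All these discs lie in $\mathcal D_k$. For the first $r$ families this follows from parts (i) and (iv) of that lemma, and for the others from part (i). By \eqref{bounds.eq} and part (ii), they lie in $\mathcal D$. Thus
\begin{equation}\label{max.eq}
\Phi_N(f_\tau)\leq\Phi_N(f)+\eta.
\end{equation}

For each family, the map $\tau\mapsto f_\tau'(0)\in\F_x$ is holomorphic. Its derivative $v$ at $\tau=0$ is $b(0)^mB_j(0)$ for the family attached to $B_j$. It is $0$ for the family attached to $B'_j$, because $k\geq2$. By Parseval's identity,
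\[
\oint_{|\tau|=\sigma}q(f'_\tau(0))\geq q(f'(0))+\sigma^2q(v).
\]
We average \eqref{max.eq} over $|\tau|=\sigma$, use parts (ii) and (iii) of Lemma \ref{deform.lemma}, and sum over the $r+n$ families. This yields
\[
|b(0)|^{2m}\sum_{j=1}^rq(B_j(0))\leq\oint|b|^{2m}\Big(\sum_j\theta'(\rho B_j)+\sum_j\theta'(B'_j)\Big)+(r+n)\Big(C\sigma+\frac\eta{\sigma^2}\Big).
\]
The integral is at most $r$, by \eqref{frames.eq} and $|b|\leq1$. Choose first $\sigma$ and then $\eta$ so that the last term is at most $\frac12$. For the corresponding disc $f$, we get
\begin{equation}\label{second.eq}
\sum_{j=1}^rq(B_j(0))\leq e^{2m\delta}\big(r+\tfrac12\big).
\end{equation}

\medskip
\noindent\textbf{\textit{Step 4. The determinant at the centre.}}

The function $w=\phi\circ f+\log|B_1\wedge\dots\wedge B_r|_0^2$ is a potential for $f^*\theta_\phi$, and it is non-negative on $\partial\D$ by \eqref{frames.eq}. Therefore
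\[
w(0)\geq-T_{\theta_\phi}(f)\geq-T_\theta(f)\geq-3.
\]
On the other hand, \eqref{second.eq} and the inequality between arithmetic and geometric means give
\[
e^{w(0)-\phi(x)}\,{\det}_0\,q=\det\big(q(B_i(0),B_j(0))\big)\leq e^{2mr\delta}\Big(1+\frac1{2r}\Big)^r\leq e.
\]
These two estimates prove \eqref{key.eq}.

\medskip
\noindent\textbf{\textit{Step 5. Construction of the metric.}}

By assumption, an admissible form exists at some point outside $\Sigma$. The right hand side of \eqref{key.eq} does not depend on $\phi$, so $u=\inf_{\phi\in\mathcal S}\phi$ is finite at that point. Hence Proposition \ref{perron.prop} applies.

Define $\|\cdot\|^2:=e^u|\cdot|_0^2$ on $\det\F|_{X^\circ}$. For every local generator $s$ of $\det\F$, the function $\log\|s\|^2$ is plurisubharmonic off $\Sing\F$. As this set has codimension at least two, the function extends plurisubharmonically across it. We obtain a singular metric on $K_\F$ with positive curvature current. Property (i) follows from Proposition \ref{perron.prop}, since $u>-\infty$ almost everywhere. Property (ii) follows by taking the infimum over $\phi$ in \eqref{key.eq}. \hfill$\square$

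\section{Nefness and numerical dimension for hyperbolic foliations}\label{nef.sect}

Theorem \ref{metric.thm}(i) and Lemma \ref{vol.lemma} show that $\nu(K_\F)\geq r$ whenever $\F$ is hyperbolic at a point outside $\Sigma$. This is the last assertion of Theorem \ref{main.thm}. The other assertions are contained in the following effective statement.

\begin{theorem}\label{brody.thm}
Let $\F$ be a foliation of rank $r\geq1$ on a projective manifold $X$ of dimension $n$, with no non-constant tangent entire curve. Let $H$ be an ample divisor and $\omega_X\in2\pi c_1(H)$ a K\"ahler form. Then there is $c>0$ such that $c\,\omega_X(f'(0))\leq1$ for all $f\colon\D\to X$ tangent to $\F$. For any such $c$:
\begin{enumerate}
\item[(i)] $\vol(K_\F+tH)\geq e^{-4}c^r\,t^{n-r}H^n$ for all $t>0$;
\item[(ii)] $K_\F$ has a singular metric with positive curvature current whose weights are locally bounded on $X\setminus\Sing\F$;
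\item[(iii)] $K_\F\cdot C\geq0$ for every irreducible curve $C\not\subset\Sing\F$.
\end{enumerate}
In particular, $K_\F$ is nef if its restriction to $\Sing\F$ is nef. If $\F$ has at most isolated singularities, then $K_\F$ is nef and $K_\F^r\cdot H^{n-r}>0$.
\end{theorem}

\begin{proof}
If no such $c$ existed, Brody's reparametrization lemma, \cite{bro}, would give a non-constant entire curve which is a locally uniform limit of maps tangent to $\F$. It would be tangent to $\F$, because $V_\F$ is closed.

Hence $c\,\omega_X|_{\F_x}$ is admissible for every $x\in X^\circ$, and Theorem \ref{metric.thm} applies. For a local generator $s$ of $\det\F$, it gives
\[
\|s\|^2\geq e^{-4}c^r|s|^2_{\omega_X}\quad\text{outside }\Sigma.
\]
Together with Theorem \ref{metric.thm}(i) and Lemma \ref{vol.lemma}, this proves (i). The left hand side is upper semicontinuous and $X\setminus\Sigma$ is dense, so the inequality holds on all of $X^\circ$. This proves (ii). The metric then pulls back to a singular metric with positive curvature on the normalization of $C$, which gives (iii). The last two statements follow from (i) and (iii).
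\end{proof}

\begin{corollary}\label{cy.cor}
Let $\F$ be a foliation of rank $r\geq1$ on a projective manifold, with $\nu(K_\F)<r$. Then $\F$ is not hyperbolic at a very general point, and some non-constant entire curve is tangent to $\F$. This applies whenever $-K_\F$ is pseudoeffective; in particular, it applies when $K_\F\equiv0$ and when $\F$ is the symplectic foliation of a non-zero Poisson structure.
\end{corollary}

\begin{proof}
The first statement is a reformulation of Theorem \ref{main.thm}. If both $K_\F$ and $-K_\F$ are pseudoeffective, then $K_\F\equiv0$ and $\nu(K_\F)=0$. For a Poisson bivector $\Pi$ of generic rank $r$, the power $\Pi^{r/2}$ is a non-zero section of $\det\F$.
\end{proof}

\begin{corollary}
Let $X$ be a projective manifold with a generically finite morphism onto a Kobayashi hyperbolic projective variety. Then $\nu(K_\F)\geq\operatorname{rank}\F$ for every non-zero foliation $\F$ on $X$.
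\end{corollary}

\begin{proof}
At a point where the morphism is a local isomorphism, the derivatives of all maps $\D\to X$ centred there are bounded. Apply Theorem \ref{main.thm}.
\end{proof}

\begin{remark}\label{sharp.rmk}
The conclusion of Theorem \ref{main.thm} is sharp. Let $X$ be the quotient of $\D^n$ by an irreducible, cocompact, torsion free lattice in $\operatorname{Aut}(\D)^n$, and let $\F$ be the foliation tangent to the first $r$ factors. There is no entire curve in $X$. The Poincar\'e metrics give $K_\F$ a semipositive curvature form of constant rank $r$, so $\nu(K_\F)=r$.

If $r<n$, no positive multiple of $K_\F$ has a non-zero section. Indeed, the squared norm of a section is plurisubharmonic along the leaves of the complementary foliation. It is therefore constant on the leaf through a point of maximum. That leaf is dense, so a non-zero section would vanish nowhere, contradicting $\nu(K_\F)>0$.
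\end{remark}

We close with two questions that our argument leaves open. The first concerns strict positivity, as Theorem \ref{metric.thm} bounds the determinant of the curvature along the leaves but not its smallest eigenvalue.

\begin{question}
Let $\F$ be a regular foliation with no non-constant tangent entire curve. Is there a closed positive current in $c_1(K_\F)$ which dominates a K\"ahler form in the directions of $\F$?
\end{question}

The second concerns integrability. In Step 3 of Section \ref{proof.sect} we used local first integrals to keep the deformed discs in $\mathcal D_k$, and we know of no substitute for them on a general directed manifold.

\begin{question}
Does Theorem \ref{main.thm} hold for saturated subsheaves of $T_X$ that are not closed under the Lie bracket?
\end{question}

\end{document}
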